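\documentclass[12pt,reqno]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\ep}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\bP}{\mathbf P}
\newcommand{\bE}{\mathbf E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cG}{\mathcal G}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Div}{div}

\title[On the logarithmic delay of KPP fronts]{On the logarithmic delay of KPP fronts in habitats that vary in space and time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
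For any $n\ge1$, we locate the front of a Fisher--KPP equation in $\R^n$ whose coefficients are periodic in space and depend on time, starting from compactly supported data. If the time dependence is periodic, or quasi-periodic with Diophantine frequencies, then Bramson's logarithmic delay holds with coefficient $(n+2)/2$, up to a bounded error and uniformly in the direction. This follows from a criterion that requires no recurrence in time. If the time dependence is random with finite range, then the coefficient is $n/2+2\gamma$, where $\gamma$ is the persistence exponent of Mallein and Mi\l o\'s. It exceeds $(n+2)/2$ unless a certain variance vanishes. The main tool is the smooth dependence of the normalized principal Floquet bundle on the coefficients, which Cantrell and Lam developed to study competition among many species.
\end{abstract}

\maketitle

\section{Introduction}

A population released in a bounded part of a favorable habitat spreads at an asymptotically constant speed, but its front falls further and further behind the position that this speed predicts. For the equation $\partial_tu=\partial_{xx}u+u(1-u)$, Bramson \cite{Bramson} proved that the front is at $2t-\frac32\log t+O(1)$. G\"artner \cite{Gartner} showed that $\frac32$ becomes $\frac{n+2}2$ in dimension $n$. Analytic proofs were later given in \cite{HNRR13,Ducrot}.

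The linear term is well understood in heterogeneous habitats. We refer to \cite{GF} for media that are periodic in space, to \cite{NRX,BHN} for media that are periodic in space and time, to \cite{Shen} for almost periodic time dependence, and to \cite{NX} for random flows. Nadin and Rossi \cite{NR} constructed transition waves for spatially periodic coefficients with general time dependence.

The logarithmic term has been studied mostly when the medium depends on only one of the two variables. In spatially periodic media it was found by Hamel, Nolen, Roquejoffre and Ryzhik \cite{HNRR16} for $n=1$, and by Shabani \cite{Shabani} in higher dimensions; see also \cite{LTZ}. In spatially homogeneous media, time dependence can change the answer. A slowly varying diffusivity can cause a delay of order $t^{1/3}$ \cite{FZ,NRR}. For branching random walks on the line whose reproduction law is drawn independently in each generation, Mallein and Mi\l o\'s \cite{MM19} found a logarithmic delay with a larger coefficient; see also \cite{Kriechbaum}.

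To our knowledge, the delay has remained undetermined for media that depend on both variables, such as a periodic landscape with seasons or an unsteady cellular flow. In this paper we determine it for periodic, quasi-periodic and random time dependence, in every dimension. Our starting point is an idea of Cantrell and Lam \cite{CL}. They replaced the principal eigenvalue by the normalized principal Floquet bundle, and showed that the bundle can be differentiated with respect to the coefficients, uniformly in time. They differentiated in the diffusion rate to compare competing species. We will differentiate in the decay rate of the front and in the phase of the environment.

\subsection{The position of the front}

We consider
\begin{equation}\label{eq:main}
\partial_tu=\cL u+f(t,x,u)\quad\text{for }t>0,\ x\in\R^n,\qquad \cL=a(t,x):D^2+b(t,x)\cdot\nabla .
\end{equation}
The initial datum $u_0\not\equiv0$ is continuous and compactly supported, with $0\le u_0\le1$. The function $f$ is Lipschitz, $f(t,x,1)=0$, and for some $c_0,C_0>0$,
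\begin{equation}\label{eq:kpp}
\max\{c_0u(1-u),\ r(t,x)u-C_0u^2\}\le f(t,x,u)\le r(t,x)u\quad\text{for }0\le u\le1 .
\end{equation}
The matrix $a$ is symmetric and uniformly elliptic. The coefficients $a,b,r$ are defined on $\R\times\R^n$, are $\mathbb Z^n$-periodic in $x$, and are bounded together with their derivatives of every order.

For each $\lambda\in\R^n$ there is a unique pair $(\psi(t,x;\lambda),H(t;\lambda))$, with $\psi$ positive, periodic in $x$ and of unit integral over a period cell, such that
\begin{equation}\label{eq:E}
E(t,x)=e^{\Lambda_t(\lambda)-\lambda\cdot x}\,\psi(t,x;\lambda),\qquad \Lambda_t(\lambda)=\int_0^tH(s;\lambda)\,ds,
\end{equation}
solves $\partial_tE=\cL E+rE$ on $\R\times\R^n$. This pair is the normalized principal Floquet bundle (Section \ref{sec:bundle}). We are mainly interested in two classes of media.

\begin{itemize}
\item[(Q)] $(a,b,r)(t,x)=(\tilde a,\tilde b,\tilde r)(\omega t,x)$, where $\tilde a,\tilde b,\tilde r$ are smooth on $\T^d\times\T^n$, and there are $c,q>0$ with $|k\cdot\omega|\ge c|k|^{-q}$ for all $k\in\mathbb Z^d\setminus\{0\}$. The case $d=1$ is that of time-periodic media.
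\item[(R)] The medium is random, with law $\bP$ and expectation $\bE$, and the bounds above are deterministic. The field $(a,b,r)$ is stationary in $t$. For some $\ell_0$, its restrictions to $\{t\le0\}$ and $\{t\ge\ell_0\}$ are independent.
\end{itemize}

In both cases $\bar H(\lambda)=\lim_{t\to\infty}\Lambda_t(\lambda)/t$ is smooth, strictly convex and superlinear, and $\bar H(0)>0$ (Corollary \ref{cor:convex}). Define
\[
I(\xi)=\max_{\lambda}\,[\lambda\cdot\xi-\bar H(\lambda)],\qquad
\mathcal C=\{\lambda:\ \bar H(\lambda)=\lambda\cdot\nabla\bar H(\lambda)\}.
\]
Each ray from the origin meets $\mathcal C$ exactly once, at the minimum point of $\bar H(\lambda)/|\lambda|$ on that ray. To leading order, the population occupies the set $\{I(x/t)\le0\}$. Our first result gives the next term.

\begin{theorem}\label{thm:Q}
Assume {\rm(Q)}, and let
\[
\Phi(t,x)=t\,I(x/t)+\frac{n+2}{2}\log t .
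\]
For each $\ep>0$ there is $K>0$ such that, for all large $t$ and all $x\in\R^n$,
\[
u(t,x)\le\ep\ \text{ if }\ \Phi(t,x)\ge K,\qquad u(t,x)\ge1-\ep\ \text{ if }\ \Phi(t,x)\le-K .
\]
\end{theorem}

Behind Theorem \ref{thm:Q} is a criterion that applies to arbitrary time dependence. Fix a level $\theta\in(0,1)$ and a vector $\lambda\neq0$, and put
\[
m_\lambda(t)=\max\{\lambda\cdot x:\ u(t,x)\ge\theta\},\qquad z(t)=\nabla_\lambda\Lambda_t(\lambda),\qquad W(t)=\Lambda_t(\lambda)-\lambda\cdot z(t).
\]

\begin{theorem}\label{thm:general}
Suppose that, for some $\alpha\in(0,\frac12)$ and $K_0>0$,
\begin{equation}\label{eq:wander}
|W(t)-W(s)|\le K_0(1+|t-s|^\alpha)\quad\text{for all }s,t\ge0 .
\end{equation}
Then $m_\lambda(t)=\Lambda_t(\lambda)-\frac{n+2}2\log t+O(1)$ as $t\to\infty$.
\end{theorem}

In a random medium $W$ typically fluctuates like a Brownian motion, and the coefficient changes. To describe it we recall the following result.

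\begin{theorem}[Mallein and Mi\l o\'s \cite{MM18}]\label{thm:MM}
Let $B,\tilde B$ be independent standard Brownian motions. For each $\beta\ge0$ there is a number $\gamma(\beta)$ such that, almost surely,
\[
\lim_{T\to\infty}\frac{\log P(1+B_s\ge\beta\tilde B_s\text{ for all }s\le T\mid\tilde B)}{\log T}=-\gamma(\beta).
\]
Moreover, $\gamma(\beta)>\gamma(0)=\frac12$ for $\beta>0$.
\end{theorem}

\begin{theorem}\label{thm:R}
Assume {\rm(R)} and let $\lambda\in\mathcal C$. Then $\sigma_W^2=\lim_{t\to\infty}\bE\,W(t)^2/t$ exists. With $\sigma^2=\lambda\cdot D^2\bar H(\lambda)\lambda$, we have
\[
\frac{\Lambda_t(\lambda)-m_\lambda(t)}{\log t}\longrightarrow\frac n2+2\gamma\Big(\frac{\sigma_W}{\sigma}\Big)\quad\text{in probability as }t\to\infty .
\]
The limit is strictly larger than $\frac{n+2}2$ if and only if $\sigma_W>0$.
\end{theorem}

\begin{remark}
For $\partial_tu=\Delta u+r(t)u(1-u)$ one has $H=|\lambda|^2+r(t)$ and $\mathcal C=\{|\lambda|^2=\bE r\}$. Hence $\sigma^2=2\bE r$ and $\sigma_W^2=\int_\R\operatorname{Cov}(r(0),r(t))\,dt$. So the larger delay already occurs in the simplest random media.
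\end{remark}

\subsection{Setting up the proofs}

Fix $\lambda$, and let
\[
\rho(t,x)=\lambda\cdot x-\Lambda_t(\lambda)=\lambda\cdot(x-z(t))-W(t).
\]
Then $E$ is comparable to $e^{-\rho}$, and $u\le CE$ by the comparison principle. The bounded function $v=u/E$ satisfies
\begin{equation}\label{eq:v}
\partial_tv=\cG v-kv,\qquad \cG=\cL+2(a\nabla\log E)\cdot\nabla,\qquad 0\le k=r-\frac fu\le C_0u .
\end{equation}
The \emph{tilted diffusion} $X$ is the process with generator $\cG$. It starts at a point $(t,x)$ and runs toward earlier times. We write $\PP,\EE$ for its law and expectation, and $p(t,x;s,y)$, $s<t$, for its transition density.

Given a continuous function $g$, the \emph{height} of $(t,x)$ above the barrier $g$ is $\lambda\cdot(x-z(t))-g(t)$. Let $p^g$ be the density of $X$ killed when its height reaches zero. We use the Feynman--Kac formula in two ways. First, for each stopping time $\tau\in[0,t]$ of $X$,
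\begin{equation}\label{eq:FKup}
v(t,x)\le\EE\,v(\tau,X_\tau).
\end{equation}
Second, if $u(t',x')\le\bar u(t')$ at all points of positive height with $s\le t'\le t$, then
\begin{equation}\label{eq:FKlow}
v(t,x)\ge\exp\Big(-C_0\int_s^t\bar u\Big)\int p^g(t,x;s,y)\,v(s,y)\,dy .
\end{equation}

The constants $c,C$ may change from line to line. They are independent of time and of starting points, deterministic under (R), and uniform for $\lambda$ in compact subsets of $\R^n\setminus\{0\}$.

\subsection{Outline of the proof}

As in \cite{Bramson,HNRR13,HNRR16}, the nonlinearity is replaced by a killing barrier, and the delay is read off from the decay of $p^g$. The difficulty is to estimate $p^g$ when there is no principal eigenfunction and $X$ does not have independent increments.

In Section \ref{sec:bundle} we differentiate the Floquet bundle. The first derivative in $\lambda$ shows that $X-z$ is within a bounded distance of a martingale, and the second identifies its variance. The derivatives in the phase give \eqref{eq:wander} under (Q). In Section \ref{sec:gauss} the bundle and its adjoint provide coordinates in which $\cG$ has divergence form, and this yields Gaussian bounds for all times. Section \ref{sec:barrier} contains the barrier estimates, and Section \ref{sec:det} completes the proofs of Theorems \ref{thm:Q} and \ref{thm:general}. Random media are treated in Section \ref{sec:random}, and Section \ref{sec:concl} contains some closing remarks. The smoothness of the bundle on the torus is proved in the Appendix.

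\section{The normalized principal Floquet bundle}\label{sec:bundle}

Fix $\mu\in(0,1)$. Let $\mathcal M=a:D^2+\hat b\cdot\nabla+\hat c$ be uniformly elliptic, with coefficients in the parabolic H\"older space $C^\mu(\R\times\T^n)$.

\begin{proposition}\label{prop:bundle}
There is a unique pair $(\psi,H)$ such that
\[
\partial_t\psi=\mathcal M\psi-H(t)\psi,\qquad\psi>0,\qquad\int_{\T^n}\psi(t,x)\,dx=1\qquad\text{for all }t\in\R .
\]
It has the following properties, with constants that depend only on the ellipticity and the norms of the coefficients.
\begin{itemize}
\item[(a)] $c\le\psi\le C$.
\item[(b)] The map $(a,\hat b,\hat c)\mapsto(\psi,H)\in C^{2+\mu}(\R\times\T^n)\times C^{\mu/2}(\R)$ is smooth. The map and each of its derivatives are bounded.
\item[(c)] If two operators agree on $[t-\ell,t]$, then their functions $\psi(t,\cdot)$ differ by at most $Ce^{-c\ell}$.
\end{itemize}
\end{proposition}

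Such bundles go back to \cite{PT}, and the solutions \eqref{eq:E} were used in \cite{Shen,NR}. Part (b) is the analogue on the torus of the theorem of Cantrell and Lam \cite[Appendix]{CL}, whose $H$ has the opposite sign. See \cite{Ruelle} for an earlier result on matrix products, and \cite{LLP,LLW} for other uses of the bundle. We prove Proposition \ref{prop:bundle} in the Appendix.

Taking $\hat b=b-2a\lambda$ and $\hat c=\lambda\cdot a\lambda-b\cdot\lambda+r$ gives \eqref{eq:E}. In particular $\Lambda_t$, $z$ and $W$ are Lipschitz in $t$. After reversing time, the proposition also gives a positive solution $E^*$ of the adjoint equation $-\partial_tE^*=(\cL+r)^*E^*$ such that $e^{-\lambda\cdot x}E^*$ is periodic. The integral of $\nu=EE^*$ over a cell is constant in time, and we normalize it to be $1$. Then
\[
E^*=e^{\lambda\cdot x-\Lambda_t(\lambda)}\psi^*,\qquad\nu=\psi\psi^*,
\]
and $\psi^*$ has the same bounds and the same smoothness in $\lambda$ as $\psi$.

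Let $\Gamma$ be the fundamental solution of $\partial_t-\cL-r$, so that $p(t,x;s,y)=\Gamma(t,x;s,y)E(s,y)/E(t,x)$. The \emph{dual diffusion} runs forward in time, and its transition density from $(s,y)$ to $(t,x)$ is
\begin{equation}\label{eq:dual}
\Gamma(t,x;s,y)\frac{E^*(t,x)}{E^*(s,y)}=\frac{\nu(t,x)}{\nu(s,y)}\,p(t,x;s,y).
\end{equation}
The two diffusions have the same bridges, so their killed densities differ by the same factor. For either diffusion, we denote by $Y_s$ the increment of $X-z$ after an elapsed time $s\ge0$, and by $\mathcal F_s$ the natural filtration.

\begin{lemma}\label{lem:mart}
For either diffusion there is a continuous martingale $N_s\in\R^n$, with $N_0=0$ and uniformly Lipschitz quadratic variation, such that $|N_s-Y_s|\le C$. For $|e|=1$ and $s<s'$,
\begin{equation}\label{eq:qv}
\Big|\,\EE\big[\langle e\cdot N\rangle_{s'}-\langle e\cdot N\rangle_s\mid\mathcal F_s\big]-\int_Je\cdot D^2_\lambda H(t;\lambda)e\,dt\,\Big|\le C,
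\end{equation}
where $J$ is the time interval traversed between the elapsed times $s$ and $s'$.
\end{lemma}

\begin{proof}
The $\lambda$-derivatives of $E$ solve the same linear equation as $E$. Therefore
\[
\Xi:=-\frac{\nabla_\lambda E}E=x-z(t)-\nabla_\lambda\log\psi
\quad\text{and}\quad
\frac{D^2_\lambda E}E=\Xi\otimes\Xi+D_\lambda^2\Lambda_t+D^2_\lambda\log\psi
\]
are annihilated by $\partial_t-\cG$. By Proposition \ref{prop:bundle}, the terms containing $\psi$ and their $x$-gradients are bounded on $\R\times\R^n$. Hence both expressions are martingales along $X$. We let $N$ be the increment of the first one. The second one then gives \eqref{eq:qv}. For the dual diffusion, use $E^*$ in place of $E$.
\end{proof}

\begin{lemma}\label{lem:Q}
Assume {\rm(Q)}. There is a smooth function $\bar H$ such that $\Lambda_t-t\bar H$ and each of its $\lambda$-derivatives are bounded in $t$, locally uniformly in $\lambda$.
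\end{lemma}

\begin{proof}
Replace $\omega t$ by $\vartheta+\omega t$, where $\vartheta\in\T^d$. The coefficients of $\mathcal M$, as elements of $C^\mu$, depend smoothly on $(\vartheta,\lambda)$. By Proposition \ref{prop:bundle}(b), the value $\mathcal H(\vartheta,\lambda)$ of $H$ at $t=0$ is a smooth function. By uniqueness, $H(t;\lambda)=\mathcal H(\omega t,\lambda)$.

The Fourier coefficients $\mathcal H_k(\lambda)$ and their $\lambda$-derivatives decay faster than every power of $|k|$. With $\bar H=\mathcal H_0$, the assertion follows from the Diophantine condition and the identity
\[
\Lambda_t-t\bar H=\sum_{k\ne0}\mathcal H_k\,\frac{e^{2\pi ik\cdot\omega t}-1}{2\pi ik\cdot\omega}.\qedhere
\]
\end{proof}

Under (R), the process $H(\cdot\,;\lambda)$ is stationary and ergodic, with bounded $\lambda$-derivatives. Thus $\bar H(\lambda)=\bE H(0;\lambda)$ is smooth, and for each $\lambda$ the quotient $\Lambda_t/t$ and its derivatives converge almost surely to $\bar H$ and its derivatives.

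\begin{lemma}\label{lem:R}
Assume {\rm(R)} and let $\lambda\in\mathcal C$. Then $\sigma_W$ exists, and $W(T\,\cdot)/\sqrt T$ converges in law to $\sigma_W$ times a Brownian motion. Moreover,
\begin{equation}\label{eq:azuma}
\bP\big(\osc_{[s,s+\ell]}W>m\sqrt\ell\,\big)\le Ce^{-cm^2}\quad\text{for all }s\in\R\text{ and }\ell,m>0 .
\end{equation}
\end{lemma}

\begin{proof}
Suppose that two media agree on $[t-\ell,t]$. Since $H=\int_{\T^n}\psi\,\mathcal M^*1$, Proposition \ref{prop:bundle}(c) shows that their values of $H(t;\cdot)$ differ by at most $Ce^{-c\ell}$ near $\lambda$. The second $\lambda$-derivatives are bounded, so by interpolation the same holds for $\nabla_\lambda H$, and hence for $W'(t)$.

Let $\mathcal E_s$ be the $\sigma$-field generated by $(a,b,r)$ up to time $s$. Since $\lambda\in\mathcal C$, we have $\bE W'=0$. Finite range dependence therefore gives $|\bE[W'(t)\mid\mathcal E_s]|\le Ce^{-c(t-s)}$ for $t\ge s$. Following Gordin \cite{Gordin}, we form
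\[
W(j)+\int_j^\infty\bE[W'(t)\mid\mathcal E_j]\,dt,\qquad j=0,1,2,\dots
\]
This is a martingale with bounded, stationary and ergodic increments, and it differs from $W(j)$ by a bounded amount. The invariance principle for such martingales \cite[Theorem 23.1]{Billingsley} and the maximal form of Azuma's inequality give the assertions. For $\ell\le1$, \eqref{eq:azuma} holds because $W$ is Lipschitz.
\end{proof}

\section{Gaussian estimates for the tilted diffusion}\label{sec:gauss}

We use Aronson's theorem \cite{Aronson}. Let $A(t,y)$ be a bounded measurable matrix, not necessarily symmetric, with $\xi\cdot A\xi\ge c|\xi|^2$. Then the fundamental solution of $\partial_t-\Div(A\nabla)$ on $\R^n$ has upper and lower Gaussian bounds, with constants depending only on $n$ and the bounds on $A$. By scaling, these bounds hold for all times.

For time-independent coefficients, estimates of the following kind are due to Norris \cite{Norris}. The device of absorbing a drift into a skew matrix appears in \cite{Osada}.

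\begin{proposition}\label{prop:gauss}
For all $s<t$ and $x,y\in\R^n$, with $\xi=(x-z(t))-(y-z(s))$,
\[
\frac{c}{(t-s)^{n/2}}\,e^{-C|\xi|^2/(t-s)}\le p(t,x;s,y)\le\frac{C}{(t-s)^{n/2}}\,e^{-c|\xi|^2/(t-s)} .
\]
By \eqref{eq:dual}, the same bounds hold for the dual diffusion.
\end{proposition}

\begin{proof}
For $t-s\le1$ this is classical, since $z$ is Lipschitz. For longer times, write
\[
\nu\,\cG\phi=\Div(\nu a\nabla\phi)+j\cdot\nabla\phi ,
\]
where $j$ is bounded and periodic. The equations for $E$ and $E^*$ give $-\partial_t\nu=\cG^*\nu$, that is, $\partial_t\nu=\Div j$.

We flatten $\nu$ by the Knothe map. Let $\nu_i(t,x_1,\dots,x_i)$ be the average of $\nu$ over the last $n-i$ variables, so that $\nu_0=1$ and $\nu_n=\nu$. Put
\[
\Psi_i(t,x)=\frac1{\nu_{i-1}}\int_0^{x_i}\nu_i(t,x_1,\dots,x_{i-1},x_i')\,dx_i' .
\]
Then $\Psi-x$ is periodic and bounded, $\partial_t\Psi$ is bounded, and $D\Psi$ is bounded and triangular with diagonal entries $\nu_i/\nu_{i-1}$. Thus $\Psi(t,\cdot)$ is uniformly bi-Lipschitz and $\det D\Psi=\nu$.

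In the variable $\Psi$, the equation $\partial_t\phi=\cG\phi$ becomes
\[
\partial_t\phi=\Div(D\Psi\,a\,D\Psi^{T}\,\nabla\phi)+q\cdot\nabla\phi,\qquad q=\nu^{-1}D\Psi\,j-\partial_t\Psi .
\]
For a test function $\eta$, the integral $\int\eta(\Psi)\nu\,dx=\int\eta$ does not depend on $t$. Differentiating it and using $\partial_t\nu=\Div j$, we find $\int q\cdot\nabla\eta=0$. So $q$ is bounded, periodic and divergence free.

Let $\bar q(t)$ be the mean of $q$, and solve $\Delta F=q-\bar q$ on the torus. The skew matrix $S_{il}=\partial_iF_l-\partial_lF_i$ is bounded by $W^{2,p}$ estimates, and $\Div(S\nabla\phi)=(q-\bar q)\cdot\nabla\phi$. Hence, in the variable $Z=\Psi+\int_0^t\bar q$, the equation takes the form $\partial_t\phi=\Div(A\nabla\phi)$, with $A$ periodic and as in Aronson's theorem.

It remains to show that $Z=x-z(t)+O(1)$. The function $\Xi$ of Lemma \ref{lem:mart} solves the equation, and $\Xi-Z$ is periodic in $Z$. Integrating the equation over a cell shows that the mean of $\Xi-Z$ is constant in time. Its oscillation is bounded, so $\Xi-Z$ is bounded, as required. For $t-s\ge1$, bounded errors and the Jacobian $\nu$ only change the constants in the Gaussian bounds.
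\end{proof}

The proof used neither $\lambda\ne0$ nor the positivity of $r$.

\begin{corollary}\label{cor:convex}
Under {\rm(Q)} or {\rm(R)}, the matrix $D^2\bar H$ is positive definite, $\bar H(\lambda)\ge c|\lambda|^2-C$, and $\bar H(0)\ge c_0$. Consequently $I$ is smooth, strictly convex and coercive, $\min I<0$, and $\mathcal C=\nabla I(\{I=0\})$ is a compact subset of $\R^n\setminus\{0\}$.
\end{corollary}

\begin{proof}
Proposition \ref{prop:gauss} gives $\EE|e\cdot Y_s|^2\ge cs$, so $e\cdot D^2\bar He\ge c$ by \eqref{eq:qv}. By comparison, $\bar H(\lambda)\ge\inf(\lambda\cdot a\lambda-b\cdot\lambda+r)$, and $r\ge c_0$ by \eqref{eq:kpp}. The remaining assertions follow from Legendre duality.
\end{proof}

\begin{lemma}\label{lem:tube}
Let $T=t-s>0$, $0<\delta\le1$ and $R\ge0$. Let $\pi:[s,t]\to\R^n$ have Lipschitz constant at most $R/\sqrt T$. Start either diffusion at the appropriate end of the curve $z+\pi$, and kill it when $|X-z-\pi|$ reaches $\delta\sqrt T$. Then its density at the other end of the curve is at least $T^{-n/2}e^{-C(R^2+\delta^{-2})}$, and it survives with probability at least $e^{-C(R^2+\delta^{-2})}$.
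\end{lemma}

\begin{proof}
Divide $[s,t]$ into $j=\lceil R^2+C_1\delta^{-2}\rceil$ steps of length $l^2=T/j$. In one step $\pi$ moves by at most $l$, while the tube has radius at least $\sqrt{C_1}\,l$.

Consider two points within distance $l$ of the curve, at the two ends of a step. The free density between them is at least $cl^{-n}$. By the strong Markov property and the upper Gaussian bound, paths that leave the tube contribute at most half of this amount, provided $C_1$ is large. The Chapman--Kolmogorov equation now gives the lower bound $c^jl^{-n}$, which proves the first assertion.

For the second, apply the first with $\delta/2$ and $R+1$ to affine perturbations of $\pi$ that move the final point by at most $\delta\sqrt T/2$. Then integrate over the final point.
\end{proof}

The next lemma turns a small lower bound for $u$ into a bound close to $1$. Let $z^0$ be the Lipschitz function $z$ obtained by taking $r=0$ and $\lambda=0$. In that case $\cG=\cL$.

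\begin{lemma}\label{lem:growth}
For each $\ep>0$ there is $C_\ep$ with the following property. If $t\ge1$ and $u(t,x)\ge\eta>0$, then
\[
u\big(t+s,\ x+z^0(t+s)-z^0(t)\big)\ge1-\ep\quad\text{for all }s\ge C_\ep(1+|\log\eta|).
\]
\end{lemma}

\begin{proof}
Let $T\ge1$ be large, and let $B_s$ be the ball of radius $\sqrt T$ about $x+z^0(t+s)-z^0(t)$. Let $U(s;m)$ solve $U'=c_0U(1-U)$ with $U(0)=m$.

Suppose that $u(t+s_0,\cdot)\ge m$ on $B_{s_0}$. Let $\phi$ solve $\partial_t\phi=\cL\phi$, starting from the indicator function of $B_{s_0}$ at time $t+s_0$. Since $0\le\phi\le1$, \eqref{eq:kpp} shows that $U\phi$ is a subsolution. Thus
\begin{equation}\label{eq:logistic}
u(t+s,\cdot)\ge U(s-s_0;m)\,\phi(t+s,\cdot)\quad\text{for }s\ge s_0 .
\end{equation}
By Proposition \ref{prop:gauss}, $\phi(t+s_0+T,\cdot)\ge c_1$ on $B_{s_0+T}$, where $c_1$ does not depend on $T$. If $c_1e^{c_0T}\ge4$, then $c_1U(T;m)\ge\min\{2m,c_1/2\}$.

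By Harnack's inequality we may start with $m=c_T\eta$ at any $s_0\in[1,T+1]$. Iterating, we obtain $u(t+s,\cdot)\ge c_1/2$ on $B_s$ for all $s\ge C_T(1+|\log\eta|)$.

Now choose $T_1$ with $U(T_1;c_1/2)\ge1-\ep/2$. Then choose $T$ so large that $\phi(t+s_0+T_1,\cdot)\ge1-\ep/2$ at the center of $B_{s_0+T_1}$. One more application of \eqref{eq:logistic} completes the proof.
\end{proof}

\section{Estimates above a subdiffusive barrier}\label{sec:barrier}

From now on $\lambda\ne0$. The use of optional stopping for moving boundaries goes back to Novikov \cite{Novikov}; see also \cite{DSW}.

\begin{lemma}\label{lem:survival}
Let $0<\alpha<\frac12$, $K>0$ and $h\ge0$. For either diffusion, put $h^\pm_s=h+\lambda\cdot Y_s\pm Ks^\alpha$, and let $\tau^\pm$ be the first zero of $h^\pm_s$.
\begin{itemize}
\item[(a)] $\PP(\tau^\pm>T)\le C(1+h)/\sqrt T$ for all $T>0$.
\item[(b)] There are $h_0,\delta,R>0$ such that, for $h=h_0$ and all $T\ge1$,
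\[
\PP\big(\tau^->T,\ h^-_T\ge\delta\sqrt T,\ |Y_T|\le R\sqrt T\big)\ge c/\sqrt T .
\]
\end{itemize}
\end{lemma}

\begin{proof}
By Lemma \ref{lem:mart} and optional stopping,
\begin{equation}\label{eq:os}
\EE[h^\pm_T;\ \tau^\pm>T]=h\pm K\,\EE(\tau^\pm\wedge T)^\alpha+O(1).
\end{equation}

(a) Since $\tau^-\le\tau^+$, it suffices to treat $\tau^+$. Let $Q=\sup_{s\le T}\sqrt s\,\PP(\tau^+>s)$. For $s\le T$ and any $T_0>0$,
\[
\EE(\tau^+\wedge s)^\alpha\le T_0^\alpha+CT_0^{\alpha-1/2}Q .
\]
The Markov property at time $s/2$ and Proposition \ref{prop:gauss} give
\[
\PP(\tau^+>s,\ h^+_s\le\delta\sqrt s)\le C\delta\,\PP(\tau^+>s/2).
\]
On the event $h_s^+>\delta\sqrt s$ we use Markov's inequality and \eqref{eq:os}. Altogether,
\[
Q\le C\delta Q+\delta^{-1}\big(h+C+KT_0^\alpha+CKT_0^{\alpha-1/2}Q\big).
\]
Taking $\delta$ small and then $T_0$ large, we obtain $Q\le C(1+h)$.

(b) By (a), $\EE(\tau^-)^\alpha\le C(1+h)^{2\alpha}$. Since $2\alpha<1$, \eqref{eq:os} allows us to fix $h=h_0$ so that $\EE[h_T^-;\tau^->T]\ge1$ for all $T$. By (a), the event $h_T^-<\delta\sqrt T$ contributes at most $C\delta$ to this expectation. By Lemma \ref{lem:mart} and (a),
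\[
\EE|Y_{\tau^-\wedge T}|^2\le C+C\,\EE(\tau^-\wedge T)\le C\sqrt T .
\]
Since $h_T^-\le h_0+|\lambda||Y_T|$, the event $|Y_T|>R\sqrt T$ contributes at most $C/R$ for $R\ge1$. For small $\delta$ and large $R$, the event in (b) therefore contributes at least $\frac12$. On that event $h^-_T\le CR\sqrt T$, which proves (b).
\end{proof}

To estimate $p^g$ we split $[s,t]$ into thirds, as is usual for ballot theorems. With $T=(t-s)/3$,
\begin{equation}\label{eq:thirds}
p^g(t,x;s,y)=\iint p^g(t,x;t-T,x')\,p^g(t-T,x';s+T,y')\,p^g(s+T,y';s,y)\,dx'dy' .
\end{equation}
By \eqref{eq:dual}, the last factor is comparable to the density of the killed dual diffusion started at $(s,y)$.

\begin{proposition}\label{prop:kernel}
Let $0<\alpha<\frac12$, and suppose that $|g(t')-g(t'')|\le K(1+|t'-t''|^\alpha)$ on $[s,t]$. Let $h,h'\ge0$ be the heights of $(t,x)$ and $(s,y)$ above $g$. Then
\[
p^g(t,x;s,y)\le C(1+h)(1+h')(t-s)^{-(n+2)/2}.
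\]
Moreover, there is $h_1$ with the following property. For each $R$ there is $c_R>0$ such that
\[
p^g(t,x;s,y)\ge c_R\,(t-s)^{-(n+2)/2}
\]
whenever $h,h'\ge h_1$, $|x-z(t)-y+z(s)|\le R\sqrt{t-s}$, and $t-s$ is large. The constants depend on $g$ only through $K$ and $\alpha$.
\end{proposition}

\begin{proof}
The middle factor in \eqref{eq:thirds} is at most $CT^{-n/2}$. The integrals of the other two factors are bounded by Lemma \ref{lem:survival}(a), applied with $h+K$ and $h'+K$. This proves the upper bound.

For the lower bound take $h_1=h_0+K$. For both diffusions, the event in Lemma \ref{lem:survival}(b) then implies survival above $g$ for a time $T$. Since $\osc g=o(\sqrt T)$, on these events the points $x'-z(t-T)$ and $y'-z(s+T)$ lie in the half-space
\[
\{\xi:\ \lambda\cdot\xi\ge\max g+\delta\sqrt T/2\},
\]
at a distance $O(\sqrt T)$ from each other. Lemma \ref{lem:tube}, applied to the segment joining them, bounds the middle factor below by $cT^{-n/2}$.
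\end{proof}

\section{Completion of the proofs of Theorems \ref{thm:Q} and \ref{thm:general}}\label{sec:det}

In this section $\kappa=\frac{n+2}2$ and $h(t,x)=\rho(t,x)+\kappa\log(1+t)$.

\begin{proposition}\label{prop:front}
Assume \eqref{eq:wander}.
\begin{itemize}
\item[(a)] If $t\ge0$ and $h=h(t,x)\ge0$, then $u(t,x)\le C(1+h)e^{-h}$.
\item[(b)] For each $R$ there is $c_R>0$ such that $u(t,x)\ge c_R$ whenever $t$ is large, $|h(t,x)|\le R$ and $|x-z(t)|\le R\sqrt t$.
\end{itemize}
\end{proposition}

\begin{proof}
(a) We must show that $v(t,x)\le C(1+h)(1+t)^{-\kappa}$. Since $v$ is bounded, we may assume that $t$ is large. Take the barrier
\[
g(s)=W(s)-\min\{\kappa\log(1+t),\ (n+3)\log(1+s)\},\qquad0\le s\le t .
\]
It satisfies the hypothesis of Proposition \ref{prop:kernel} uniformly in $t$, and $(t,x)$ has height $h$. Let $s_*\le\sqrt{1+t}$ be the time at which the two terms in the minimum agree. Let $\tau$ be the time at which $X$, running backward from $(t,x)$, first meets the barrier. Set $\tau=0$ if it does not meet it.

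Since $v\le Ce^\rho u$ and $u_0$ has compact support,
\[
v(\tau,X_\tau)\le
\begin{cases}
C(1+t)^{-\kappa}&\text{if }\tau\ge s_*,\\
C(1+\tau)^{-n-3}\,u(\tau,X_\tau)&\text{if }\tau<s_* .
\end{cases}
\]
Comparison with the supersolutions $Ce^{Cs-e\cdot y}$, $|e|=1$, gives $u(s,y)\le\min\{1,Ce^{Cs-|y|}\}$. The maximal displacement of $X$ in unit time has bounded exponential moments. For an integer $0\le j<s_*$, we condition on $X_{j+1}=y$. The height of $(j+1,y)$ is at most $C(1+j+|y|)$, so Proposition \ref{prop:kernel} yields
\begin{align*}
\EE[u(\tau,X_\tau);\ j\le\tau<j+1]&\le\frac{C(1+h)}{t^\kappa}\int_{\R^n}(1+j+|y|)\min\{1,e^{Cj-|y|}\}\,dy\\
&\le C(1+h)\,t^{-\kappa}(1+j)^{n+1}.
\end{align*}
We multiply by $(1+j)^{-n-3}$, sum over $j$, and apply \eqref{eq:FKup}. This proves (a).

(b) Now take
\[
g(s)=W(s)-\kappa\log(1+s)+d(s),\qquad d(s)=\min\{s,t-s\}^\alpha,\qquad1\le s\le t .
\]
By (a), at points of positive height we have $u\le\bar u(s):=C(1+d(s))e^{-d(s)}$. The integral of $\bar u$ is bounded independently of $t$.

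Choose a unit ball, independent of $t$, whose points have height at least $h_1$ at time $1$. On it $v(1,\cdot)\ge c$. By \eqref{eq:FKlow} and Proposition \ref{prop:kernel}, we have $v(t,x)\ge ct^{-\kappa}$ if $h(t,x)=h_1$ and $|x-z(t)|\le(R+1)\sqrt t$. At such points $u\ge c$.

Every point in (b) lies at a bounded distance from such a point at time $t-1$. Harnack's inequality completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:general}]
The upper bound for $m_\lambda$ is Proposition \ref{prop:front}(a). For the lower bound, choose $x$ with $h(t,x)=0$ and $x-z(t)$ parallel to $\lambda$. Then $|x-z(t)|=O(t^\alpha)$, so $u(t,x)\ge c$. By Lemma \ref{lem:growth}, a fixed time later $u\ge\theta$ at a point within bounded distance of $x$. Since $\Lambda_t$ is Lipschitz in $t$, the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Q}]
By Lemma \ref{lem:Q}, $W$ is bounded uniformly for $\lambda\in\mathcal C$. So Proposition \ref{prop:front} holds uniformly on this compact set.

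Given $(t,x)$ with $t$ large, let $\xi$ be a point of $\{I=0\}$ nearest to $x/t$, and take $\lambda=\nabla I(\xi)\in\mathcal C$. Then $\bar H(\lambda)=\lambda\cdot\xi$ and $\nabla\bar H(\lambda)=\xi$. Hence
\[
z(t)=t\xi+O(1),\qquad h(t,x)=\lambda\cdot(x-t\xi)+\kappa\log t+O(1).
\]
If $|I(x/t)|\le t^{-2/3}$, then $|x/t-\xi|\le Ct^{-2/3}$, and Taylor's formula gives
\begin{equation}\label{eq:taylor}
h(t,x)=\Phi(t,x)+O(1),\qquad|x-z(t)|\le Ct^{1/3}.
\end{equation}
If $I(x/t)>t^{-2/3}$, then $x/t-\xi$ is a positive multiple of $\lambda$ of length at least $ct^{-2/3}$. Hence $h(t,x)\ge ct^{1/3}$. These two cases cover $\{\Phi\ge0\}$, so the first assertion follows from Proposition \ref{prop:front}(a).

By \eqref{eq:taylor} and Proposition \ref{prop:front}(b), there are $T_0\ge1$ and $c>0$ such that $u\ge c$ on $\{\Phi=0,\ t\ge T_0\}$. After decreasing $c$, we also have $u(T_0,\cdot)\ge c$ on the compact set $\{\Phi(T_0,\cdot)\le0\}$.

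Let $t\ge T_0$ and $\Phi(t,x)\le-K$. Follow the curve $s\mapsto(s,\,x+z^0(s)-z^0(t))$ backward from $s=t$, until $\Phi=0$ or $s=T_0$. At the point reached, $u\ge c$. The derivatives of $\Phi$ are bounded on $\{\Phi\le0,\ t\ge T_0\}$, so the elapsed time is at least $\min\{K/C,\,t-T_0\}$. For large $K$ and $t$, Lemma \ref{lem:growth} gives $u(t,x)\ge1-\ep$.
\end{proof}

\section{Random media and the proof of Theorem \ref{thm:R}}\label{sec:random}

In this section we assume (R), fix $\lambda\in\mathcal C$, and put
\[
\gamma=\gamma(\sigma_W/\sigma),\qquad\kappa=\frac n2+2\gamma .
\]
Start either diffusion at a deterministic time, and let $w(s)$ be the increment of $W$ after an elapsed time $s$. Above a barrier of the form $W+\text{const}$, the height is $h_s=h+\lambda\cdot Y_s-w(s)$. Let $\tau$ be its first zero. By stationarity, the next lemma is uniform in the starting time.

\begin{lemma}\label{lem:rsurvival}
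Let $\ep>0$. There is $L>0$ such that, for all large $T$, the following hold for every starting point with $\bP$-probability at least $1-\ep$.
\begin{itemize}
\item[(a)] If $0\le h\le(\log T)^2$, then $\PP(\tau>T)\le T^{-\gamma+\ep}$.
\item[(b)] If $h\ge\log T$, then $\PP(\tau>T,\ h_T\ge\sqrt T,\ |Y_T|\le L\sqrt T)\ge T^{-\gamma-\ep}$.
\end{itemize}
\end{lemma}

\begin{proof}
Fix a small $\eta>0$ and a large $R$ that is a power of $2$. Call a block $[S,RS]$ \emph{good} if both of the following hold for every position of the diffusion at the elapsed time $S$.
\begin{itemize}
\item[(i)] From a height at most $2\gamma(\log R)\sqrt S$, the probability of surviving the block is at most $R^{-\gamma+\eta}$.
\item[(ii)] From a height at least $\sqrt S$, the probability of surviving the block and ending at a height at least $\sqrt{RS}$ is at least $2R^{-\gamma-\eta}$.
\end{itemize}

\emph{Step 1. If $R$ is large, then $\bP([S,RS]\text{ is not good})\le\eta^2$ for all $S\ge S_*(R)$.}

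First consider the Brownian model $h+\sigma B-\sigma_W\tilde B$, with $\tilde B$ frozen and $S=1$. By Theorem \ref{thm:MM} and scaling, the survival probability over $[1,R]$ is $R^{-\gamma+o(1)}$ in probability as $R\to\infty$. This holds both for $h=2\gamma\log R+1$ and for $h=\frac12$. By the FKG inequality, asking in addition for a final height at least $2\sqrt R$ costs a factor that is bounded below in probability. We fix $R$ so large that, outside an event of probability $\eta^2/2$, these modified versions of (i) and (ii) hold with a factor $2$ to spare.

Now let $S\to\infty$. Let $Q_s$ be the increment of $\langle\lambda\cdot N\rangle$ over $[S,S+s]$, minus the integral of $\lambda\cdot D^2_\lambda H\lambda$ over the corresponding time interval. The process $Q$ is Lipschitz, and \eqref{eq:qv} gives
\[
\EE Q_s^2=2\,\EE\int_0^s\EE[Q_s-Q_{s'}\mid\mathcal F_{S+s'}]\,dQ_{s'}\le Cs .
\]
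Combining this with the ergodic theorem, we see that the increment of $\langle\lambda\cdot N\rangle$ is $\sigma^2s+o(S)$ on the whole block, in probability and uniformly in the starting position.

By the Dubins--Schwarz theorem, the following therefore holds with $\bP$-probability tending to $1$. From every position, the increment of $\lambda\cdot Y$ stays within $\frac14\sqrt S$ of $\sigma$ times a Brownian motion throughout the block, except on an event of $\PP$-probability at most $\frac12R^{-\gamma-\eta}$. By Lemma \ref{lem:R}, the increment of $w$ can be coupled to $\sigma_W\tilde B$ within $\frac14\sqrt S$, with probability tending to $1$. The margins in the Brownian model absorb these errors. This proves Step 1.

\emph{Step 2. Proof of {\rm(a)}.}

Let $T_j=R^{j-J}T$ for $0\le j\le J$, where $J$ is chosen so that $(\log T)^4\le T_0<R(\log T)^4$. Define
\[
V_j=e^{h_{T_j}/\sqrt{T_j}}\,1_{\{\tau>T_j\}},\qquad Z_j=\frac{|w(T_{j+1})-w(T_j)|}{\sqrt{T_{j+1}}} .
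\]
Suppose that $\tau>T_j$ and $h_{T_j}=y\sqrt{T_j}$, and let $P_j$ be the conditional probability of surviving the next block. H\"older's inequality and Proposition \ref{prop:gauss} give
\[
\EE[V_{j+1}\mid\mathcal F_{T_j}]\le C_\eta\,e^{Z_j+y/\sqrt R}P_j^{1-\eta}\le C_\eta\,e^{Z_j}\big(e^{-y/2}P_j^{1-\eta}\big)V_j ,
\]
where $C_\eta\ge1$ does not depend on $R$. The factor in parentheses is at most $1$. On a good block it is at most $R^{-(1-\eta)(\gamma-\eta)}$: use (i) if $y\le2\gamma\log R$, and the factor $e^{-y/2}$ otherwise. Hence, if $J'$ blocks are not good,
\[
\log\PP(\tau>T)\le\log\EE V_0+\sum_{j<J}(\log C_\eta+Z_j)-(J-J')(1-\eta)(\gamma-\eta)\log R .
\]
The first term is bounded above in probability. By \eqref{eq:azuma}, we may take $R$ so large that $\log C_\eta+\bE Z_j\le\eta^2\log R$. By Markov's inequality, with $\bP$-probability at least $1-2\eta$, the sum is at most $\eta J\log R$ and $J'\le\eta J$. Since $J\log R\sim\log T$, assertion (a) follows for small $\eta$.

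\emph{Step 3. A rough lower bound.}

For $S\ge1$, let $\Omega(S)$ be the smallest $m\ge1$ such that
\[
|w(S+s)-w(S)|\le\tfrac12\sqrt S+ms/\sqrt S\quad\text{for }0\le s\le S .
\]
Applying \eqref{eq:azuma} to intervals of length $2^iS/m$, $i\ge0$, we get
\[
\bP(\Omega(S)>m)\le C\sum_{i\ge0}e^{-c2^im}\le Ce^{-cm}\quad\text{for }m\ge1.
\]
Now apply Lemma \ref{lem:tube} on $[S,2S]$, with $\delta|\lambda|\le\frac14$, to the straight path of velocity $(\Omega(S)+2)\lambda/(|\lambda|^2\sqrt S)$. It shows that, from any height at least $\sqrt S$, the following event has probability at least $e^{-C\Omega(S)^2}$: the diffusion survives until $2S$, ends at a height at least $\sqrt{2S}$, and $|Y_{2S}-Y_S|\le C\Omega(S)\sqrt S$.

\emph{Step 4. Proof of {\rm(b)}.}

Let $T_j=R^{j-J}T$ again, but now with $1\le T_0<R$. Since $h\ge\log T$, with probability at least $\frac12$ the diffusion survives until $T_0$, with $h_{T_0}\ge\sqrt{T_0}$ and $|Y_{T_0}|\le C_R$.

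On a good block we use (ii), and require also $|Y_{T_{j+1}}-Y_{T_j}|\le C_R\sqrt{T_{j+1}}$. If $C_R$ is large, Proposition \ref{prop:gauss} shows that the probability is still at least $R^{-\gamma-\eta}$. We divide each other block into $\log_2R$ dyadic intervals and use Step 3.

The intersection of these events has probability at least $\frac12T^{-\gamma-\eta}e^{-CA}$, where $A$ is the sum of $\Omega(S)^2$ over the dyadic intervals $[S,2S]$ in the blocks that are not good. By Step 1 and the Cauchy--Schwarz inequality,
\[
\bE A\le C\eta\log T+C_R .
\]
So $A\le\sqrt\eta\log T$ with $\bP$-probability at least $1-C\sqrt\eta$ when $T$ is large. On the same intersection,
\[
|Y_T|\le C_R\sqrt T+C\sum_S\Omega(S)\sqrt S,
\]
where the sum runs over all the dyadic intervals. The right side has $\bP$-expectation at most $C_R\sqrt T$. Taking $\eta$ small and then $L$ large proves (b).
\end{proof}

\begin{proposition}\label{prop:rkernel}
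Let $\ep,R>0$, let $g=W+\text{\rm const}$, and let $s<t$ be deterministic with $T=(t-s)/3\to\infty$. With $\bP$-probability tending to $1$, the following hold for all $x,y$.
\begin{itemize}
\item[(a)] If both heights are at most $(\log T)^2$, then $p^g(t,x;s,y)\le T^{-\kappa+\ep}$.
\item[(b)] If both heights are at least $\log T$ and $|x-z(t)-y+z(s)|\le R\sqrt T$, then $p^g(t,x;s,y)\ge T^{-\kappa-\ep}$.
\end{itemize}
\end{proposition}

\begin{proof}
We use \eqref{eq:thirds}, and apply Lemma \ref{lem:rsurvival} to both diffusions with an arbitrary $\eta<\ep/3$ in place of $\ep$. The middle factor is at most $CT^{-n/2}$, which gives (a).

For (b), we need a lower bound for the middle factor. Here both $x'$ and $y'$ have height at least $\sqrt T$, and their distance in the frame moving with $z$ is at most $(R+2L)\sqrt T$. By Lemma \ref{lem:R} and tightness, there is $L'$ with the following property. With $\bP$-probability at least $1-\eta$, the function $W$ is within $\frac18\sqrt T$, on the middle third, of a function $\tilde W$ with Lipschitz constant $L'/\sqrt T$.

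Let $\pi$ be the sum of $\tilde W\lambda/|\lambda|^2$ and an affine function, chosen so that $z+\pi$ joins the two points. The height along this curve is at least $\frac34\sqrt T$. Lemma \ref{lem:tube} therefore gives the lower bound $c_\eta T^{-n/2}$. Since $\eta$ is arbitrary, (b) follows.
\end{proof}

We also need to move a lower bound for $v$ over a logarithmic distance at a negligible cost.

\begin{lemma}\label{lem:transfer}
Fix $R>0$. Let $\ell$ be large, $S=\ell^{3/2}$ and $s\ge1$. Suppose that $\osc_{[s,s+S]}W\le\ell^{0.9}$ and $|x-z(s+S)-y+z(s)|\le R\ell$. Then
\[
v(s+S,x)\ge e^{-3\ell^{0.9}}\min\{v(s,y),\ e^{\rho(s+S,x)}\}.
\]
\end{lemma}

\begin{proof}
Let $\pi$ be the affine path from $y-z(s)$ to $x-z(s+S)$ over the interval $[s+1,s+S]$. Consider the tube of radius $2\sqrt S$ about $z+\pi$. Let $\phi$ solve $\partial_t\phi=\cG\phi$ in the tube with zero lateral data. At time $s+1$, let it equal the indicator function of the central unit ball. Then $0\le\phi\le1$, and Lemma \ref{lem:tube} gives
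\[
\phi(s+S,x)\ge cS^{-n/2}e^{-C\ell^2/S}\ge e^{-C\sqrt\ell}.
\]

Put $m=e^{-2\ell^{0.9}}\min\{v(s,y),e^{\rho(s+S,x)}\}$. In the tube,
\[
\rho\ge\min\{\rho(s,y),\ \rho(s+S,x)\}-\ell^{0.9}-C\sqrt S .
\]
Since $v\le Ce^\rho$, it follows that $C_0mE\le1/S$ there. By \eqref{eq:kpp}, the function $me^{-(t-s)/S}\phi E$ is then a subsolution of \eqref{eq:main} in the tube. It lies below $u$ at time $s+1$, by Harnack's inequality for \eqref{eq:v}. The comparison principle gives the result.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:R}]
Let $\ell=\log t$ and $0<\ep<1$. Each statement below holds with $\bP$-probability tending to $1$.

For the upper bound, take $g=W-\kappa\ell$. On this barrier $v\le Ct^{-\kappa}$. Suppose that $-(\kappa-\ep)\ell\le\rho(t,x)\le\ell$. By \eqref{eq:FKup} and Proposition \ref{prop:rkernel}(a),
\[
v(t,x)\le Ct^{-\kappa}+\int p^g(t,x;0,y)\,v(0,y)\,dy\le Ct^{-\kappa+\ep/2}.
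\]
Hence $u(t,x)\le Ct^{-\ep/2}$. If $\rho(t,x)>\ell$, then $u\le CE\le C/t$. Therefore
\[
m_\lambda(t)\le\Lambda_t(\lambda)-(\kappa-\ep)\ell .
\]

For the lower bound, put
\[
S=\ell^{3/2},\qquad t_1=1+S,\qquad t_3=t-\ell^{0.95},\qquad t_2=t_3-S .
\]
By \eqref{eq:azuma}, the oscillation of $W$ on $[1,t_1]$ and on $[t_2,t_3]$ is at most $\ell^{0.9}$. For $i=1,2,3$, choose $x_i$ with $x_i-z(t_i)$ parallel to $\lambda$ and
\[
\rho(t_1,x_1)=\rho(t_2,x_2)=3\ell,\qquad\rho(t_3,x_3)=-(\kappa+\ep)\ell .
\]
Since $v(1,0)\ge c$, Lemma \ref{lem:transfer} gives $v(t_1,\cdot)\ge ce^{-3\ell^{0.9}}$ on the unit ball about $x_1$.

Above the barrier $g=W+\ell$ we have $u\le CE\le C/t$. Also, $|x_2-z(t_2)|/\sqrt t$ is bounded in probability. So \eqref{eq:FKlow} on $[t_1,t_2]$ and Proposition \ref{prop:rkernel}(b), applied with $\ep/2$, give
\[
v(t_2,x_2)\ge t^{-\kappa-\ep}=e^{\rho(t_3,x_3)} .
\]
A second application of Lemma \ref{lem:transfer} yields $u(t_3,x_3)\ge ce^{-3\ell^{0.9}}$. By Lemma \ref{lem:growth}, $u(t,x)\ge\theta$ at a point $x$ with $|x-x_3|\le C\ell^{0.95}$. Consequently
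\[
m_\lambda(t)\ge\Lambda_t(\lambda)-(\kappa+\ep)\ell-C\ell^{0.95}.
\]
Since $\ep$ is arbitrary, this proves the convergence. The last assertion follows from Theorem \ref{thm:MM}.
\end{proof}

\section{Conclusion}\label{sec:concl}

The logarithmic delay of Bramson and G\"artner was known to persist in spatially periodic habitats that are constant in time. We have shown that, when such a habitat also changes in time, the delay is governed by the single function $W=\Lambda_t-\lambda\cdot\nabla_\lambda\Lambda_t$, which is built from the principal Floquet bundle and its derivative. If the increments of $W$ are subdiffusive in the sense of \eqref{eq:wander}, the coefficient remains $(n+2)/2$. This includes all smooth time-periodic and Diophantine quasi-periodic media, however large the heterogeneity. In random media of finite range, diffusive fluctuations of $W$ increase the coefficient.

Two questions are not answered here. We do not prove convergence of $u$ to a front profile. In the random case our error is $o(\log t)$, and we do not identify a centering for which the error is tight, as \cite{Kriechbaum} does for branching random walks.

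\appendix

\section{Proof of Proposition \ref{prop:bundle}}

\subsection{Existence and uniqueness}

Over a unit time step, the fundamental solution $\Gamma_0$ of $\partial_t-\mathcal M$ on $\T^n$ lies between two positive constants. Let $\phi$ be a positive solution for $t\ge s$. Then $\sup\phi(t,\cdot)\le C\inf\phi(t,\cdot)$ for $t\ge s+1$.

The quotient of any other solution by $\phi$ evolves by the Markov kernels
\[
\Gamma_0(t+1,x;t,y)\,\phi(t,y)/\phi(t+1,x),
\]
which are bounded below by a positive constant for $t\ge s+1$. Its oscillation therefore shrinks by a fixed factor at each step. It follows that two positive solutions on $[t-\ell,t]$, $\ell\ge1$, normalized to have integral $1$ at time $t$, differ at that time by at most $Ce^{-c\ell}$.

This proves uniqueness and (c). It also shows that the normalized solutions starting from $1$ at time $-j$ converge as $j\to\infty$, which gives existence and (a). Schauder estimates on unit time intervals bound $\psi$ in $C^{2+\mu}$, and bound $H=\int_{\T^n}\mathcal M\psi$ in $C^{\mu/2}$.

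\subsection{Smooth dependence on the coefficients}

As in \cite{CL}, we apply the implicit function theorem. Consider
\[
(\psi,H;a,\hat b,\hat c)\longmapsto\Big(\partial_t\psi-\mathcal M\psi+H\psi,\ \int_{\T^n}\psi\,dx-1\Big)\in C^\mu(\R\times\T^n)\times C^{1+\mu/2}(\R).
\]
This is a continuous polynomial map of degree two. Write the variation of $\psi$ as $\psi\chi$, and that of $H$ as $\zeta$. Inverting the derivative in $(\psi,H)$ then amounts to solving
\begin{equation}\label{eq:lin}
\partial_t\chi-\cG_0\chi+\zeta(t)=F,\qquad\int_{\T^n}\psi\chi\,dx=G(t),
\end{equation}
for given $F\in C^\mu$ and $G\in C^{1+\mu/2}$. Here $\cG_0=a:D^2+(\hat b+2a\nabla\log\psi)\cdot\nabla$. We have just seen that the propagator of $\cG_0$ contracts oscillations exponentially.

Let $\chi_j$ solve $\partial_t\chi_j-\cG_0\chi_j=F$ with $\chi_j(-j,\cdot)=0$. By Duhamel's formula, $\osc\chi_j(t,\cdot)\le C\|F\|_\infty$. On each unit time interval we subtract a constant from $\chi_j$ and apply the Schauder estimates. This bounds $\partial_t\chi_j$, $\nabla\chi_j$ and $D^2\chi_j$ in $C^\mu$ by $C\|F\|_{C^\mu}$ for $t\ge-j+1$.

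Put $M_j(t)=\int\psi\chi_j\,dx$. Since $\int\partial_t\psi\,dx=0$, the derivative $M_j'$ is bounded in $C^{\mu/2}$ by $C\|F\|_{C^\mu}$. The pair $(\chi_j-M_j+G,\ M_j'-G')$ solves \eqref{eq:lin} for $t>-j$. Along a subsequence it converges locally to a solution on $\R\times\T^n$ satisfying
\[
\|\chi\|_{C^{2+\mu}}+\|\zeta\|_{C^{\mu/2}}\le C\big(\|F\|_{C^\mu}+\|G\|_{C^{1+\mu/2}}\big).
\]

Suppose that $F=0$ and $G=0$. The term $\zeta(t)$ does not affect oscillations, so a bounded solution $\chi$ is independent of $x$. The constraint gives $\chi=0$, and then $\zeta=0$.

Thus the derivative is an isomorphism, and the norm of its inverse depends only on the ellipticity and the norms of the coefficients. The local solution given by the implicit function theorem is positive by (a), so it is the Floquet bundle by uniqueness. Differentiating the equation repeatedly gives the bounds in (b). \qed

\end{document}
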